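\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\mf}{\mathfrak}
\newcommand{\erg}{/\!\!/}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dist}{dist}

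\title{Measure equivalence for connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify connected Lie groups, and more generally almost connected, locally compact, second countable groups, up to measure equivalence. No assumption is made on unimodularity, rank, centre or integrability. In particular, this classifies all lattices in connected Lie groups up to measure equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Gromov's measure equivalence \cite{Gro} is governed by two opposite phenomena. Countably infinite amenable groups form a single class \cite{OW}, whereas simple Lie groups of higher rank and their lattices are rigid, by the work of Zimmer \cite{Zim84} and Furman \cite{Fur99}. Deprez and Li \cite{DL} extended the definition to all locally compact, second countable (lcsc) groups. Koivisto, Kyed and Raum \cite{KKR} proved that it then corresponds to orbit equivalence of probability measure preserving actions, and that the amenable lcsc groups fall into three classes. Recently, the treeable lcsc groups were shown to fall into six classes \cite{GPTTW}.

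A connected Lie group is an extension of a semisimple group by an amenable one, so both phenomena are present in it at once. The question of how much of such a group is remembered by its orbit structures goes back to Zimmer \cite{Zim81}, who recovered the semisimple quotient under higher rank hypotheses. The results of Cowling--Zimmer \cite{CZ}, Gaboriau \cite{Gab} and Monod--Shalom \cite{MS} distinguish many semisimple groups with factors of rank one. Regarding the radical, the closest earlier result that we know is Witte's theorem \cite{Wit}, which extends superrigidity of a cocycle from an ergodic Levi subgroup with factors of higher rank to the whole group. In this paper we answer the question for all connected Lie groups.

The answer is stated in terms of a normal form. Let $\mf g=\mf s\ltimes\mf r$ be a Levi decomposition of a real Lie algebra, where $\mf s$ has no compact factors and $\ad(\mf r)$ has only real eigenvalues. Let $R$ and $\tilde S$ be the simply connected Lie groups of $\mf r$ and $\mf s$, and let $S$ be the group of real points of the simply connected algebraic group of $\mf s$. For a homomorphism $\zeta$ from $\pi_1(S)\subset\tilde S$ to the centre $\mf z(\mf g)$, put
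\[
G(\mf g,\zeta):=(\tilde S\ltimes R)\big/\{(\gamma,\exp(-\zeta(\gamma)))\mid\gamma\in\pi_1(S)\}.
\]
We call $G=G(\mf g,\zeta)$ \emph{standard} if $\zeta$ vanishes on the fundamental groups of the rank one factors of $S$. Let $\mf n$ be the ideal generated by $[\mf s,\mf r]$ and the image of $\zeta$. The ideals $\mf n$ and $\mf p:=\mf s+\mf n$ define closed, connected, normal subgroups $N_G\subset P_G$. Conjugation and the modular function give a homomorphism
\[
\pi_G\colon G/P_G\longrightarrow\Out(P_G)\times\RR_+,
\]
whose image we denote by $O_G$.

\begin{theoremletter}[see Proposition \ref{prop:standard} and Theorem \ref{thm:main}]
Every almost connected lcsc group is measure equivalent to an explicitly constructed standard group. Two standard groups $G$ and $H$ are measure equivalent if and only if both of the following hold.
\begin{itemize}
\item[(i)] There is an isomorphism $P_G\to P_H$ which carries $O_G$ onto $O_H$.
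\item[(ii)] The maps $\pi_G$ and $\pi_H$ are both injective or both non-injective.
\end{itemize}
\end{theoremletter}

By \cite[Theorem A]{KKR}, this also decides which connected Lie groups admit orbit equivalent, essentially free, ergodic, probability measure preserving actions. Since a lattice is measure equivalent to its ambient group, it classifies the lattices in connected Lie groups, and with them the groups $\mathbf G(\ZZ)$ for all linear algebraic $\QQ$-groups $\mathbf G$.

For $\mf s=0$ the invariants take three values, which are the three classes of \cite{KKR}. Outside the amenable case the modular function carries far more information. For instance, consider the groups $(\SL_2(\RR)\times\RR)\ltimes(\RR^2\oplus\RR)$, where $t\in\RR$ acts by $e^t$ on $\RR^2$ and by $e^{at}$ on $\RR$. They are pairwise inequivalent for $a\in\RR$, although for $a\neq-2$ their radicals all lie in one class. In the other direction, the universal cover of $\SU(n,1)$ is measure equivalent to $\SU(n,1)\times\RR$.

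The main step is the following rigidity theorem. It applies even when the Levi factor is $\SL_2(\RR)$, whose own cocycles have no rigidity at all.

\begin{theoremletter}[see Theorem \ref{thm:linear}]
Measure equivalent standard groups $G$ and $H$ admit an ergodic coupling whose cocycle $c\colon G\times X\to H$ satisfies $c(n,x)=\theta_x(n)$ for $n\in N_G$, where each $\theta_x\colon N_G\to N_H$ is an isomorphism of Lie groups.
\end{theoremletter}

As the cocycle need not be integrable, it cannot be linearized by an ergodic theorem. Instead we compare two conditionally independent copies of it, a device inspired by Popa's proof of cocycle superrigidity \cite{Pop}. We show that the large scale limits of their difference solve an elliptic system of difference equations. The solution space is finite dimensional, and a spectral gap then forces the difference to be bounded in probability. Theorem A also requires distinguishing the simple groups of rank one from each other, which is done in Section \ref{sec:simple} by means of $L^p$-cohomology.

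\section{Preliminaries}

\subsection{Couplings and cocycles}
In this section we fix our conventions and collect two lemmas on cocycles. All groups are lcsc, $\lambda_G$ is a left Haar measure, $\Delta_G$ is the modular function, and pmp stands for probability measure preserving. An identity involving a group element is required to hold almost everywhere for each such element. The space of ergodic components of an action $M\curvearrowright X$ is denoted by $X\erg M$.

A \emph{coupling} of $G$ and $H$ is a non-singular $G\times H$-space $\Omega$, isomorphic to $H\times X$ as an $H$-space and to $G\times X'$ as a $G$-space, such that the induced actions $G\curvearrowright X$ and $H\curvearrowright X'$ preserve probability measures $\mu$ and $\mu'$ in the given classes. If one exists, the groups are \emph{measure equivalent} (ME). We refer to \cite[Section 3]{KKR} for the following facts: ME is an equivalence relation extending the usual one for countable groups, almost every ergodic component of a coupling is a coupling, and a group is ME to its closed subgroups of finite covolume. The product of a coupling with a pmp $G\times H$-space is clearly a coupling. If $K\triangleleft G$ is compact and $Z$ is a free pmp $G$-space, then $G/K\times Z$ is a coupling of $G$ and $G/K$.

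On $\Omega=H\times X$ we have $g.(h,x)=(hc(g,x)^{-1},g.x)$ for a cocycle $c\colon G\times X\to H$, which we are free to replace by a cohomologous one. For $T\leq G$, a map $f$ from $X$ to an $H$-space is called \emph{$T$-equivariant} if $f(g.x)=c(g,x)f(x)$ for $g\in T$. Through $(h,x)\mapsto hf(x)$, these are the same as the $T$-invariant, $H$-equivariant maps on $\Omega$.

A family of measurable maps on a probability space is \emph{tight} if the family of their laws is. A cocycle $\alpha$ of a pmp action is tight on a set $T$ if $\{\alpha(t,\cdot)\}_{t\in T}$ is tight. This depends only on the cohomology class. It holds for compact $T$, since cocycles are continuous in measure, and it passes from $T_1$ and $T_2$ to $T_1T_2$. The next lemma is standard.

\begin{lem}\label{lem:tight}
Let $T\curvearrowright(X,\mu)$ be pmp and let $\alpha\colon T\times X\to L$ be a cocycle.
\begin{itemize}
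\item[(i)] The cocycle $\alpha$ is tight if and only if there is an equivariant map $X\to\Prob(L)$. If $L$ has no non-trivial compact subgroup, it is then a coboundary.
\item[(ii)] If the skew product has a non-zero invariant vector in $L^2(X\times L)$, then $\alpha$ is tight over a non-null invariant subset of $X$.
\item[(iii)] If $L$ is amenable and $(T,M)$ has relative property (T), then $\alpha$ is tight on $M$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu\colon X\to\Prob(L)$ be equivariant. If a compact set $C$ has mass greater than $1/2$ for both $\nu_x$ and $\nu_{t.x}$, then $\alpha(t,x)\in CC^{-1}$, so $\alpha$ is tight. An invariant vector $\xi$ gives such a map on a non-null set by normalizing $|\xi(x,\cdot)|^2$, which proves (ii). Conversely, let $\alpha$ be tight and let $X_1$ be non-null and invariant. For a large compact set $C$, the vector $\xi=1_{X_1\times C}$ satisfies $\inf_t\langle t\xi,\xi\rangle>0$, so $L^2(X_1\times L)$ has a non-zero invariant vector. Exhaustion gives $\nu$. If $L$ has no non-trivial compact subgroup, it acts freely and properly on $\Prob(L)$, so there is an equivariant Borel map $\Prob(L)\to L$. This proves (i).

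For (iii), take compactly supported, almost invariant unit vectors $\xi_k\in L^2(L)$. The positive definite functions $t\mapsto\int\langle\alpha(t,x)\xi_k,\xi_k\rangle\,d\mu(x)$ tend to $1$ uniformly on compact sets. Hence they do so uniformly on $M$, which gives tightness.
\end{proof}

Given a coupling, a closed subgroup $M\leq G$ and a closed normal subgroup $M'\triangleleft H$, we write $M\prec M'$ if $c|_{M\times X}$ is a coboundary modulo $M'$. Equivalently, there is an $M$-invariant, $H$-equivariant map $\Omega\to H/M'$. We use the same notation with $G$ and $H$ interchanged.

\begin{lem}\label{lem:prec}
If $M\prec M'\prec M''$, then $M$ has relatively compact image in $G/M''$. If $M\prec M'\prec M$, then $\Omega\erg(M\times M')$ is a coupling of $G/M$ and $H/M'$.
\end{lem}

\begin{proof}
We may assume that $c(M\times X)\subset M'$. Then $M$ acts on $\Omega/M'=H/M'\times X$ in the second coordinate only, so it preserves a probability measure in the given class. The image of this measure under the equivariant map $\Omega/M'\to G/M''$ is an $M$-invariant probability measure, which proves the first claim. For the second, note that $\Omega\erg(M\times M')=H/M'\times X\erg M$, and symmetrically.
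\end{proof}

\subsection{Measures on projective spaces}
Let $E$ be a finite dimensional real vector space. We use two classical facts, for which we refer to \cite[Section 3.2]{Zim84} and \cite{Dan}.
\begin{itemize}
\item[(P1)] Let $L$ be an open subgroup of an algebraic subgroup of $\GL(E)$. Its orbits in $\Prob(\PP E)$ are locally closed. The stabilizer $L_\nu$ of a measure $\nu$ contains the pointwise fixer $I_\nu$ of its support as a cocompact normal subgroup. In particular, $L_\nu$ has finitely many components.
\item[(P2)] If a subgroup of $\GL(E)$ is generated by one-parameter groups with positive eigenvalues, then its invariant probability measures on $\PP E$ are supported on its fixed points.
\end{itemize}
By (P1), if an $L$-valued cocycle of an ergodic action has an equivariant map to $\Prob(\PP E)$, then after passing to a cohomologous cocycle the map is a constant $\nu$ and the cocycle takes values in $L_\nu$.

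\begin{lem}\label{lem:density}
Let $c\colon G\times X\to H$ be the cocycle of a coupling, and let $H$ act on $E$ through a surjection onto a connected semisimple group without compact factors. Every $G$-equivariant map $X\to\Prob(\PP E)$ takes its values in $\Prob(\PP(E^H))$. In particular, an equivariant field of subspaces of $E$ consists of $H$-invariant subspaces.
\end{lem}

\begin{proof}
The map corresponds to an $H$-equivariant map on $\Omega/G=X'$. Its integral is $H$-invariant, so (P2) applies. For subspaces, pass to exterior powers.
\end{proof}

\subsection{Extensions of amenable groups}
Here we describe the only non-trivial construction of couplings that we need. Let a non-compact amenable group $A$ act freely, ergodically and pmp on $Z$, and let $Z_0$ be a cross section; see \cite[Section 2]{KKR}. The orbit relation restricts to an ergodic, aperiodic relation $\mathcal R$ on $Z_0$, which is hyperfinite by \cite{CFW}. It carries the cocycle $a\colon\mathcal R\to A$ defined by $a(z',z).z=z'$. The measure on $Z$ lifts through the countable-to-one map $A\times Z_0\to Z$ to a measure $\lambda_A\times\mu_0$, and the Radon--Nikodym cocycle of $\mu_0$ is $\Delta_A\circ a$.

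\begin{lem}\label{lem:glue}
Let $P$ be a closed normal subgroup of both $G$ and $H$, with $A=G/P$ and $A'=H/P$ non-compact and amenable. Suppose that free, ergodic, pmp actions $A\curvearrowright Z$ and $A'\curvearrowright Z'$ have the same cross section relation $(Z_0,\mathcal R)$, with cocycles $a$ and $a'$. Suppose also that, for some Borel map $\phi\colon Z_0\to A'$, the elements $a(z',z)$ and $\phi(z')a'(z',z)\phi(z)^{-1}$ have the same image in $\Out(P)$. Then $G$ and $H$ are ME.
\end{lem}

\begin{proof}
Let $\tau$ be a transformation generating $\mathcal R$. Lift $a(\tau z,z)$ and $\phi(\tau z)a'(\tau z,z)\phi(z)^{-1}$ measurably to elements of $G$ and $H$ which induce the same automorphism of $P$. They generate cocycles $\alpha_n(z)$ and $\alpha'_n(z)$ of the $\ZZ$-action with the same property. Hence the sets
\[
\{(gp\,\alpha_n(z)^{-1},\,hp\,\alpha'_n(z)^{-1},\,\tau^nz)\mid p\in P,\ n\in\ZZ\}
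\]
partition $G\times H\times Z_0$. Let $\Omega$ be the quotient, with $G\times H$ acting by left multiplication. By freeness, forgetting $h$ maps each of these sets bijectively onto a fibre of the map $G\times Z_0\to Z$, $(g,z)\mapsto g.z$. A Borel section of this map identifies $\Omega$ with $H\times Z$, with the product measure class and the given action of $G$ on $Z$. In the same way, $(h,z)\mapsto h\phi(z).z$ identifies $\Omega$ with $G\times Z'$.
\end{proof}

To apply the lemma we will use the classification of cocycles of hyperfinite relations.

\begin{thm}[Golodets--Sinel'shchikov \cite{GS}]\label{thm:GS}
For $i=1,2$, let $\mathcal R_i$ be an ergodic, aperiodic, hyperfinite, non-singular relation with Radon--Nikodym cocycle $\varrho_i$, and let $\alpha_i$ be a cocycle of $\mathcal R_i$ into an lcsc group $O$. Suppose that the cocycles $(\alpha_i,\varrho_i)$ are recurrent and that their Mackey actions of $O\times\RR_+$ are isomorphic. Then, after restricting to subsets of positive measure, there is an isomorphism $\mathcal R_1\to\mathcal R_2$ carrying $\alpha_1$ to a cocycle cohomologous to $\alpha_2$.
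\end{thm}

\subsection{Standard groups}
Let $G=G(\mf g,\zeta)$ be as in the introduction, write $N=N_G$ and $P=P_G$, and let $\iota\colon\tilde S\to G$ be the natural map. The group $S$ is connected, has finite centre and is the direct product of its simple factors. Every finite dimensional representation of $\mf s$ integrates to $S$. The exponential map of $R$ is bijective and its connected subgroups are closed. Its quotients by connected normal subgroups have no non-trivial compact subgroups. The group $N$ is nilpotent, and
\[
G/R=S,\qquad G/N=S\times R/N,\qquad G/P=R/N,\qquad\mf r=\mf n+\mf r^{\mf s},
\]
where $\mf r^{\mf s}$ is the centralizer of $\mf s$ in $\mf r$. Let $D$ be the group of elements of $R\cap\ker\Delta_G$ which centralize $N$. It is normal in $G$, and it is connected because the eigenvalues of $\ad(\mf r)$ are real.

\begin{lem}\label{lem:structure}
If $G$ is standard, then $(G,N)$ has relative property (T) and $\ker\pi_G=DN/N$.
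\end{lem}

\begin{proof}
By Cornulier's theorem \cite{Cor}, $G$ has property (T) relative to the closed subgroup generated by $[\iota\tilde S,R]$ and the images of the Kazhdan factors of $\tilde S$. As $G$ is standard, this subgroup contains $[\iota\tilde S,R]\exp\zeta(\pi_1(S))$, which is cocompact in $N$.

If $\mf d$ is the Lie algebra of $D$, then $\mf d=\mf d^{\mf s}+[\mf s,\mf d]\subset\mf d^{\mf s}+\mf n$, and $\mf d^{\mf s}$ centralizes $\mf p$. So $DN/N\subset\ker\pi_G$. Conversely, let $r\in R\cap\ker\Delta_G$ act on $P$ as $\iota(s)n$ does, with $n\in N$. Then $s$ is central, so $\Ad(rn^{-1})|_{\mf p}$ has finite order. Its eigenvalues are positive, so it is trivial and $rn^{-1}\in D$.
\end{proof}

\begin{prop}\label{prop:standard}
Every almost connected lcsc group is ME to a standard group.
\end{prop}

\begin{proof}
We may pass to closed cocompact normal subgroups and to quotients by compact normal subgroups. By the Gleason--Yamabe theorem we may therefore start from a connected Lie group $((K\times\tilde S)\ltimes R_0)/\Gamma_0$. Here $K$ is compact semisimple, $R_0$ is simply connected and solvable, and $\Gamma_0$ is discrete and central. After replacing $\Gamma_0$ by a subgroup of finite index, we have $\Gamma_0\subset\pi_1(S)\times Z(R_0)$, and we may then discard $K$.

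Next we remove the rotations from $R_0$, following the shadow construction of Auslander and Green \cite{AG}. The identity component of the Zariski closure of $\Ad(R_0)$ in $\Aut(\mf r_0)$ has the form $T\ltimes R_+$, where $T$ is a compact torus and $R_+$ has positive eigenvalues. By the Levi decomposition of algebraic groups we can choose $T$ to commute with $S$. Let $p\colon R_0\to T$ be the resulting homomorphism, and let $R$ be the kernel of the homomorphism $R_0\rtimes T\to T$, $(r,t)\mapsto p(r)t$. Then $R$ is $S$-invariant and simply connected, $\Ad(R)$ has positive eigenvalues, and $Z(R_0)\subset R$.

The torus $T$ acts trivially on the vector group $Z(R_0)^0$ and on the discrete group $Z(R_0)/Z(R_0)^0$, and hence on $Z(R_0)$. Thus $(\tilde S\ltimes R_0)/\Gamma_0$ and $(\tilde S\ltimes R)/\Gamma_0$ are both cocompact and normal in $((\tilde S\times T)\ltimes R_0)/\Gamma_0$.

Put $\mf g=\mf s\ltimes\mf r$, $E=\pi_1(S)\otimes\RR$ and $\zeta_1(\gamma)=\gamma\otimes1$. The map $\tilde S\ltimes R\to G(\mf g\oplus E,\zeta_1)$ has finite kernel and closed, cocompact, normal image. It sends $\Gamma_0$ to a discrete subgroup of the vector group $\mf z(\mf g)\oplus E$. Dividing by the linear span of this subgroup, we arrive at a group which we again denote by $G=G(\mf g,\zeta)$.

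It remains to show that $\zeta$ may be replaced by zero on a rank one factor $S_1$. If $\pi_1(S_1)\neq0$, then $S_1=\SU(n,1)$ with $n\geq1$ and $\pi_1(S_1)=\ZZ$. Let $z$ be the image of the generator under $\zeta$, and let $H$ be the group obtained by replacing $z$ by $0$. Using a Borel section of $\tilde S\to S$, identify both $G$ and $H$ with the set $R\times S$. The two products then differ by the central factor $\exp(e(s_1,s_1')z)$, where $e$ is the $2$-cocycle of the covering $\tilde S_1\to S_1$.

There is a cocompact lattice $\Gamma\leq S_1$ on which the real class of $e$ is a sum of cup products of classes of degree one. For $n=1$ any surface group will do. For $n\geq2$ this is proved by Stover and Toledo \cite{ST} for suitable congruence lattices of simple type. So, up to a coboundary which we absorb into the coordinates, $e|_\Gamma$ is pulled back from a normalized cocycle on a quotient $\ZZ^d$ of $\Gamma$. The preimages of $\Gamma$ in $G$ and $H$ have finite covolume, and their products agree whenever one of the two factors maps to $0\in\ZZ^d$. They are therefore extensions of $\ZZ^d$ with the same kernel and the same outer action, and Lemma \ref{lem:glue} applies.
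\end{proof}

\section{Measure equivalence of simple groups}\label{sec:simple}

In this section we treat the simple groups. We transport a bounded cocycle through the coupling, as in \cite{MS,BFS}, but with coefficients in an $L^p$-space. The resulting primitive is only measurable, and we handle it with a dimension argument in the spirit of \cite{Gab}.

\begin{lem}\label{lem:L0}
Let $\Lambda$ be a group with a finite classifying space and let $(Y,\eta)$ be a pmp $\Lambda$-space. If a cocycle with values in $\ell^2\Lambda$ is a coboundary in the module $L^0(Y,\ell^2\Lambda)$ of measurable maps, then it vanishes in reduced $\ell^2$-cohomology.
\end{lem}

\begin{proof}
In the cellular complex, the cocycle is a vector $\omega=d\xi\in(\ell^2\Lambda)^a$, and $d$ is a matrix over $\ZZ\Lambda$. Put $\mathcal M=L^\infty(Y)\rtimes\Lambda$, so that $L^2\mathcal M=L^2(Y,\ell^2\Lambda)$, and put $\xi_n=1_{\{\|\xi\|\leq n\}}\xi$. Then $\omega-d\xi_n\in(L^2\mathcal M)^a$ is supported on a set $Y_n$ with $\eta(Y_n)\to0$. Let $\Pi\in M_a(L\Lambda)$ be the projection onto the orthogonal complement of the image of $d$. Then $\Pi\omega$ lies in $\Pi1_{Y_n}(L^2\mathcal M)^a$, whose closure is a right $\mathcal M$-module of dimension at most $a\,\eta(Y_n)$. Hence $\Pi\omega=0$.
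\end{proof}

\begin{thm}\label{thm:simple}
Let $L$ and $L'$ be connected, non-compact, simple Lie groups with trivial centre. If they are ME, then they are isomorphic. If moreover their rank is at least two, then the cocycle of every ergodic coupling is cohomologous to an isomorphism.
\end{thm}

\begin{proof}
The cocycles are Zariski dense by Lemma \ref{lem:density}. So if one of the groups has higher rank, both claims follow from Zimmer's superrigidity theorem \cite[Theorem 5.2.5]{Zim84}. In rank one, the Cowling--Haagerup constant and the set of degrees of the non-zero $\ell^2$-Betti numbers of a lattice are ME invariants \cite{CZ,Gab}; see also \cite[Section 3]{Fur11}. They distinguish all pairs except the following, where $k\geq2$. In each case we fix a symmetric space $\BB$ of $L'$, a totally geodesic subspace $\BB_0$ of dimension $2k$, a closed $k$-form $\alpha$ and an exponent $p$.
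\begin{itemize}
\item[(C)] $L=\SO_0(2k,1)$ and $L'=\mathrm{PU}(k,1)$. Here $\BB=\BB_0$ is the ball in $\CC^k$, $\alpha=\operatorname{Re}(dz_1\wedge\dots\wedge dz_k)$ and $\frac{2k}{k+1}<p<\frac{2k-1}{k}$.
\item[(R)] $L=\SO_0(2n+1,1)$ and $L'=\SO_0(2k+1,1)$ with $1\leq n<k$. Here $\BB$ is the Poincar\'e ball in $\RR^{2k+1}$, $\BB_0=\{x_{2k+1}=0\}$, $\alpha=dx_1\wedge\dots\wedge dx_k$ and $2<p<\frac{4k}{2k-1}$.
\end{itemize}
Up to a constant, the pointwise norm $|\alpha|$ is $(1-|z|^2)^{(k+1)/2}$ in case (C) and $(1-|x|^2)^k$ in case (R). Hence $|\alpha|$ lies in $L^p(\BB)$, restricts to an $L^2$-function on $\BB_0$, and changes by a bounded factor over bounded distances. The restriction of $\alpha$ to $\BB_0$ is a non-zero harmonic $L^2$-form.

Choose torsion-free cocompact lattices $\Gamma\leq L$ and $\Lambda\leq L'$, and suppose that they have a measure preserving coupling $\Sigma$. By Pansu's theorem, a cocompact lattice in $\SO_0(q+1,1)$ has no $\ell^p$-cohomology in degree $k$ if $k<q/p$ or $k>q/p+1$; see \cite{Pan} and \cite[Section 6]{BR}. In both cases this gives $H^k(\Gamma,\ell^p\Gamma)=0$. Using a finite free resolution, the open mapping theorem and a measurable selection of primitives, we get $H^k(\Gamma,L^p(\Gamma\times Z))=0$ for every standard $\sigma$-finite measure space $Z$.

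\emph{A measurable primitive.} Let $[b_0,\dots,b_k]$ be the straight simplex spanned by points of $\BB$, and put
\[
\omega(b_0,\dots,b_k)(g)=\int_{g^{-1}[b_0,\dots,b_k]}\alpha,\qquad g\in L'.
\]
Since $k\geq2$, these simplices have bounded volume \cite{IY}. By Minkowski's inequality and Stokes' theorem, $\omega$ is a bounded, $L'$-equivariant cocycle with values in $L^p(L')$.

Let $o\in\BB_0$ be the origin. Choose a $\Lambda$-equivariant map $u\colon\Sigma\to\Lambda$, a $\Gamma$-equivariant map $u'\colon\Sigma\to\Gamma$, and a $\Lambda$-equivariant Borel map $w\colon\BB\to\Lambda$ with finitely many values on bounded sets. For $\sigma\in\Sigma$, put $f_\sigma(\gamma)=u(\gamma^{-1}\sigma)o$ and $f'_\sigma(b)=u'(w(b)^{-1}\sigma)$. As $\omega$ is bounded and $\Lambda\backslash\Sigma$ has finite measure, the family $f_\sigma^*\omega$ is a $\Gamma$-cocycle with values in $L^p(\Lambda\backslash(\Sigma\times L'))$. This module has the form $L^p(\Gamma\times Z)$, so $f_\sigma^*\omega=d\vartheta_\sigma$ for an equivariant family $\vartheta_\sigma\colon\Gamma^k\to L^p(L')$. With $e=f_\sigma\circ f'_\sigma$, the cochain
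\[
\xi_\sigma(b_1,\dots,b_k)=\vartheta_\sigma(f'_\sigma b_1,\dots,f'_\sigma b_k)+\sum_{i=1}^k(-1)^i\omega(b_1,\dots,b_i,eb_i,\dots,eb_k)
\]
satisfies $d\xi_\sigma=\omega$. It depends only on the image $y$ of $\sigma$ in $Y=\Gamma\backslash\Sigma$, and it is $\Lambda$-equivariant. For fixed $y$ and for $b_i$ in a bounded set, the functions $|\xi_y(b_1,\dots,b_k)|$ are dominated by a single $F\in L^p(L')$. Indeed, the first term takes finitely many values, and the others are $O(|\alpha|(g^{-1}o))$.

\emph{Restriction to $\BB_0$.} Let $\Lambda_0\leq L'$ be discrete and torsion-free, acting cocompactly on $\BB_0$. For a probability density $\varphi\in C_c(L')$ whose support moves $o$ by at most $1$, write $F^\varphi(g)=\int F(gh)\varphi(h)\,dh$. We claim that for $0\leq F\in L^p(L')$,
\begin{equation}\label{eq:restrict}
\sum_{\lambda\in\Lambda_0}F^\varphi(g\lambda)^2<\infty\quad\text{for almost all }g\in L'.
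\end{equation}
In case (C) this is clear, as $p<2$. In case (R), let $C\subset L'$ be compact and left invariant under the stabilizer of $o$, and put $r=d(o,\lambda o)$. For any $b\in\BB$, the set of $g\in C$ with $d(g\lambda o,b)\leq1$ has measure $O(e^{-2kr})$. Jensen's inequality gives $\int_CF^\varphi(g\lambda)^p\,dg=O(e^{-2kr})$, and so $\int_CF^\varphi(g\lambda)^2\,dg=O(e^{-4kr/p})$. There are $O(e^{(2k-1)r})$ elements of $\Lambda_0$ moving $o$ by at most $r$. Since $4k/p>2k-1$, this proves \eqref{eq:restrict}.

The group $\Lambda_0$ acts from the right on $Y'=\Lambda\backslash(Y\times L')$, preserving a finite measure. By \eqref{eq:restrict}, the formula
\[
\xi^0_{(y,g)}(\lambda_1,\dots,\lambda_k)(\lambda)=\xi_y(g\lambda_1o,\dots,g\lambda_ko)^\varphi(g\lambda)
\]
defines a $\Lambda_0$-cochain with values in $L^0(Y',\ell^2\Lambda_0)$. Its coboundary does not depend on $(y,g)$. It is obtained by integrating the closed form $\alpha^\varphi=\int\varphi(h)(h^{-1})^*\alpha\,dh$ over straight simplices in $\BB_0$. By Lemma \ref{lem:L0} and the $L^2$-de Rham theorem \cite{Dod}, $\alpha^\varphi|_{\BB_0}$ is orthogonal to all harmonic $L^2$-forms. But as $\varphi$ concentrates at the identity, $\alpha^\varphi|_{\BB_0}\to\alpha|_{\BB_0}$ in $L^2$ by dominated convergence. This is a contradiction.
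\end{proof}

\section{Rigidity of cocycles}

Throughout this section $G$ and $H$ are measure equivalent standard groups. We write $R,S,N,D$ for the groups attached to $G$, and $R',S',N',D'$ for those attached to $H$.

\subsection{The radical and the simple factors}
We first match the normal subgroups of $G$ and $H$, using Zimmer's algebraic hulls. For countable groups, results of this kind are due to Monod and Shalom \cite{MS}. Let $L_i$ and $L_j'$ be the adjoint groups of the simple factors $S_i$ of $S$ and $S_j'$ of $S'$. Let $M_i$ and $M_j'$ be the kernels of $G\to L_i$ and $H\to L_j'$.

\begin{prop}\label{prop:radical}
There is an ergodic coupling for which $R\prec R'\prec R$, $N\prec N'\prec N$ and, after renumbering, $M_i\prec M_i'\prec M_i$ for all $i$. In particular $L_i\simeq L_i'$ and $\mf s\simeq\mf s'$.
\end{prop}

\begin{proof}
Start with any ergodic coupling. Fix $L=L'_j$, with Lie algebra $\mf l$, and let $\alpha$ be the image of $c$ in $L$. For a closed subgroup $T\leq G$, consider the $T$-equivariant maps $\nu\colon X\to\bigsqcup_E\Prob(\PP E)$, where $E$ runs over the countably many finite dimensional representations of $L$. Such maps can be pasted along $T$-invariant sets. So there is one for which the dimension, and then the number of components, of the stabilizer $L^T_x$ of $\nu_x$ is minimal almost everywhere. Taking product measures and Segre embeddings, we see that $L^T_x$ fixes $\nu'_x$ for every other such map $\nu'$. We make three observations.
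\begin{itemize}
\item[(a)] If $L^T_x=1$ almost everywhere, then $\alpha|_T$ is a coboundary, by (P1).
\item[(b)] If $T$ is amenable or $\alpha$ is tight on $T$, there is a $T$-equivariant map to $\Prob(\PP\mf l)$. Hence $L^T_x\neq L$ almost everywhere.
\item[(c)] If $M$ normalizes $T$ and $L^M_x=L$ almost everywhere, then $L^T_x\in\{1,L\}$ almost everywhere.
\end{itemize}
For (c), note that $x\mapsto L^T_x$ is $M$-equivariant by uniqueness. The Lie algebra of $L_x^T$ is therefore an ideal. Where it is zero, the uniform measure on the finite set $L^T_x\subset\PP(\operatorname{End}\mf l)$ is $L$-invariant, so $L_x^T$ is central.

By Lemma \ref{lem:density}, $L^G_x=L$. So for a normal subgroup $T$, ergodicity and (c) show that $L^T$ is constantly $1$ or constantly $L$. By (b), $L^R=1$. Let $G_i$ be the preimage of $S_i$ in $G$. If all $L^{G_i}$ were trivial, then $\alpha$ would be tight on $G$ by (a), contradicting (b). So $L^{G_i}=L$ for some $i$. Let $T$ be the preimage of a closed, cocompact, solvable subgroup of $\prod_{k\neq i}S_k$. It is amenable and normalized by $G_i$, so $L^T=1$. Thus $\alpha$ is tight on $T$, and hence on $M_i$. It follows that $L^{M_i}=1$, that is, $M_i\prec M_j'$.

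We have assigned an index $i$ to each $j$, and by symmetry an index $j$ to each $i$. By Lemma \ref{lem:prec} the two assignments are mutually inverse, and corresponding groups $L_i$ and $L'_j$ are ME. They are isomorphic by Theorem \ref{thm:simple}.

Since $R$ lies in every $M_i$, we obtain an $R$-invariant, $H$-equivariant map $\Omega\to S'/Z(S')$, and symmetrically. Let $\Gamma\leq S$ and $\Gamma'\leq S'$ be torsion-free lattices. The group $S'$ acts freely and properly on $S'/Z(S')\times S'/\Gamma'$, so this space has an equivariant Borel map to $S'$. Replacing $\Omega$ by an ergodic component of $\Omega\times S/\Gamma\times S'/\Gamma'$, we get $R\prec R'\prec R$.

We may now assume that $c(R\times X)\subset R'$. The image of $c$ in the amenable group $H/P_H=R'/N'$ is a coboundary on $N$, by Lemmas \ref{lem:tight} and \ref{lem:structure}. Hence $N\prec N'$, and symmetrically $N'\prec N$.
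\end{proof}

\subsection{Linearization}
Fix a coupling as in Proposition \ref{prop:radical}. By the end of its proof, we may assume that
\begin{equation}\label{eq:normal}
c(R\times X)\subset R'\quad\text{and}\quad c(N\times X)\subset N'.
\end{equation}
Then $c(g,\cdot)$ is $N$-invariant modulo $N'$. Modulo $R'$, the cocycle $c$ descends to a cocycle $\bar c\colon S\times X_0\to S'$, where $X_0=X\erg R$. Lemma \ref{lem:density} applies to $S$-equivariant maps on $X_0$. It also applies to maps equivariant under a lattice $\Gamma\leq S$, as one sees by averaging their translates over $S/\Gamma$.

Let $S=KB$ be an Iwasawa decomposition, with $K$ compact and $B$ split solvable. By the Howe--Moore theorem, $B$ and all lattices in $S$ act ergodically on $X_0$.

\begin{lem}\label{lem:proper}
Let $W$ be a non-trivial irreducible $S'$-module. There is a measurable field of proper subspaces $W_x\subset W$, $x\in X_0$, such that every $B$-equivariant map $\nu\colon X_0\to\Prob(\PP W)$ satisfies $\nu_x(\PP W_x)=1$.
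\end{lem}

\begin{proof}
Such maps exist because $B$ is amenable. Choose one for which the span $W_x$ of the support of $\nu_x$ has maximal dimension. Taking convex combinations shows that all others are supported in $\PP W_x$. Suppose that $W_x=W$, and let $L$ be the image of $S'$ in $\GL(W)$, with Lie algebra $\mf l$. By (P1) we may assume that $\nu$ is constant and that $\bar c(B\times X_0)$ maps into $L_\nu$.

The group $I_\nu$ is diagonalizable, since the lines that it preserves span $W$. So $L_\nu$ acts on the Lie algebra of $I_\nu$ through a finite group. If this Lie algebra is zero, then $L_\nu$ is compact. In either case some non-zero $\sigma\in\mf l$ has a bounded $L_\nu$-orbit.

Let $S$ act on measurable maps $X_0\to\mf l$ through $\Ad\bar c$. The constant map $\sigma$ has a bounded $B$-orbit, and thus a tight $S$-orbit. Its translates span an $S$-equivariant field of subspaces. By Lemma \ref{lem:density} and ergodicity, this field is a constant non-zero ideal $\mf j$. The operator $\Ad\bar c(s,x)$ maps $(s'\sigma)(x)$ to $(ss'\sigma)(s.x)$, so the cocycle $\Ad\bar c|_{\mf j}$, with values in $\SL(\mf j)$, is tight. Lemma \ref{lem:tight} now gives an $S$-equivariant map $X_0\to\Prob(\PP\mf j)$, contradicting Lemma \ref{lem:density}.
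\end{proof}

Let $W$ be a composition factor of the $H$-module $\mf n'$. Then $N'$ acts trivially on $W$ and $R'$ acts by positive scalars, so $W$ is an irreducible $S'$-module. Let $\rho(g,x)\in\GL(W)$ be the action of $c(g,x)$. It is $N$-invariant in $x$, it is trivial for $g\in N$, and it is a positive multiple of the action of $\bar c(g,x)$.

Similarly, let $Z\subset Z^+\subset N$ be connected normal subgroups of $G$ such that $V=Z^+/Z$ is a composition factor of $N$. It is a vector group, central in $N/Z$ and irreducible under $S$. Put $X_1=X\erg Z$, and let $(Y,\eta)$ be the relatively independent square of $X_1$ over $X_1\erg V$, with the diagonal action of $G$. The following proposition is the heart of the paper.

\begin{prop}\label{prop:key}
Let $b\colon G\times X_1\to W$ be Borel and put $\beta(g,(x_1,x_2))=b(g,x_1)-b(g,x_2)$. Suppose that $\beta$ vanishes on $Z\times Y$ and that
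\[
\beta(gg',y)=\beta(g,g'.y)+\rho(g,g'.y)\beta(g',y).
\]
Then $\beta$ is tight on $V$.
\end{prop}

\begin{proof}
If $S'$ acts trivially on $W$, then $(\beta,\rho)$ is a cocycle into the amenable group $W\rtimes\RR_+$, and Lemmas \ref{lem:tight} and \ref{lem:structure} apply. So assume that it acts non-trivially.

By a theorem of Witte Morris \cite{Mor}, $S$ has a $\QQ$-form whose $\QQ$-rank equals its real rank and over which all its real representations are defined. We may therefore choose $B$, a lattice $\Gamma\leq S$, a $\Gamma$-invariant lattice $\Lambda\subset V$ and a primitive vector $v_0\in\Lambda$ such that $B$ preserves the ray $\RR_+v_0$. To let them act on $Y$, we lift $B$ to $\tilde S$ and replace $\Gamma$ by its preimage there. We write $x\in X_0$ for the image of $y\in Y$, and $gv$ for the conjugate of $v\in V$ by $g\in G$. The cocycle identity gives
\begin{equation}\label{eq:E}
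\beta(gv,g.y)-\rho(g,y)\beta(v,y)=\beta(g,v.y)-\beta(g,y).
\end{equation}
For fixed $g$, the right hand side is tight as $v$ ranges over $V$.

For a subspace $V'\subset V$, let $Y(V')$ be the largest subset of $Y$, modulo null sets, over which $\beta$ is tight on $V'$. By \eqref{eq:E} we have $g.Y(V')=Y(gV')$. In particular these sets are $V$-invariant, and $Y(V'+V'')=Y(V')\cap Y(V'')$. Suppose, towards a contradiction, that the $G$-invariant set $Y_\infty=Y\setminus Y(V)$ is non-null.

Equip $Y_\infty\times[1,T]$ with the probability measure proportional to $d\eta\,dt/t$. We write $o(1)$ for a function of $(y,t)$ which tends to zero in probability as $T\to\infty$, and $O(1)$ for one which is bounded in probability. Both notions are preserved by the substitutions $(g.y,t)$, $((tv).y,t)$ and $(y,\lambda t)$, for fixed $g$, $v$ and $\lambda>0$. Limits of measures on a product $X_0\times Q$ are taken against bounded functions which are measurable on $X_0$ and continuous on $Q$. Subsequential limits exist when the first marginal is fixed and the second marginals are tight. Define
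\[
F=F_{y,t}\colon\Lambda\to W,\qquad F(u)=\beta(tu,y).
\]

\emph{Step 1: the directions of the increments.} Let $0\neq u\in\Lambda$. By Lemma \ref{lem:tight}, the skew product of $\RR u$ over $Y\setminus Y(\RR u)$ has no non-zero invariant $L^2$-function. Apply the mean ergodic theorem to the indicator function of a large ball in $W$, and pass from Ces\`aro to logarithmic averages. This gives
\begin{equation}\label{eq:diverge}
|F(u)|\to\infty\quad\text{in probability over }Y\setminus Y(\RR u).
\end{equation}
The set $Y\setminus Y(\RR v_0)$ is $B$-invariant. By \eqref{eq:E} and \eqref{eq:diverge}, every limit of the laws of $(x,[F(v_0)])$ over this set is a $B$-invariant measure on $X_0\times\PP W$. By Lemma \ref{lem:proper}, it is carried by the spaces $\PP W_x$. Over $Y(\RR v_0)$ we have $F(v_0)=O(1)$. In both cases,
\[
\dist(F(v_0),W_x)\leq o(1)|F(v_0)|+O(1).
\]
For $\gamma\in\Gamma$ put $W_x^\gamma=\bar c(\gamma,\gamma^{-1}.x)W_{\gamma^{-1}.x}$. Since $F(u+v)-F(u)=\beta(tv,(tu).y)$, another use of \eqref{eq:E} gives
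\begin{equation}\label{eq:direction}
\dist\big(F(u+\gamma v_0)-F(u),W^\gamma_x\big)\leq o(1)|F(u+\gamma v_0)-F(u)|+O(1)
\end{equation}
for all $u\in\Lambda$ and $\gamma\in\Gamma$.

\emph{Step 2: ellipticity.} Let $\mathcal C_x\subset\PP V^*\times\PP W$ be the closed set of pairs $([\ell],[w])$ such that $w\in W^\gamma_x$ for every $\gamma$ with $\ell(\gamma v_0)\neq0$. We claim that $\mathcal C_x$ is empty for almost every $x$. The vectors $w$ occurring in $\mathcal C_x$ span a $\Gamma$-equivariant field of subspaces. Where $\mathcal C_x\neq\emptyset$, this subspace is $W$ by Lemma \ref{lem:density}, so there are pairs $([\ell_a],[w_a])\in\mathcal C_x$ such that the $w_a$ form a basis. As $V$ is irreducible, each function $s\mapsto\ell_a(sv_0)$ is non-zero. By the Borel density theorem, some $\gamma\in\Gamma$ satisfies $\prod_a\ell_a(\gamma v_0)\neq0$. Then $W_x^\gamma=W$, contrary to Lemma \ref{lem:proper}. This proves the claim.

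By compactness, there are a finite set $\Gamma_x\subset\Gamma$ and a number $\delta_x>0$ such that
\[
\bigcap\{W^\gamma_x\mid\gamma\in\Gamma_x,\ |\ell(\gamma v_0)|>\delta_x\}=0\quad\text{for all unit vectors }\ell\in V^*.
\]
Apply this with $\ell=\langle u/|u|,\cdot\rangle$ for a Euclidean structure on $V$. We obtain a radius $r_x$ with the following property. For each $u\in\Lambda$ with $|u|>r_x$, there are finitely many points $u_\gamma=u\pm\gamma v_0$ with $|u_\gamma|<|u|$ whose spaces $W^\gamma_x$ have zero intersection. We choose $r_x$ measurably, and so large that the ball of this radius contains a basis of $\Lambda$. For $|u|>r_x$, \eqref{eq:direction} gives
\[
|F(u)|\leq O(1)\sum_\gamma\dist(F(u),W^\gamma_x)\leq o(1)|F(u)|+O(1)\Big(1+\sum_\gamma|F(u_\gamma)|\Big).
\]
Put $\|F\|_x=\max_{|u|\leq r_x}|F(u)|$. Induction on $|u|$ shows that $|F(u)|\leq O(1)(1+\|F\|_x)$ for every $u\in\Lambda$. The same induction, without error terms, shows that $\|\cdot\|_x$ is a norm on
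\[
\mathcal E_x=\{f\colon\Lambda\to W\mid f(0)=0,\ f(u+\gamma v_0)-f(u)\in W^\gamma_x\text{ for all }u\in\Lambda,\ \gamma\in\Gamma\}.
\]
In particular, $\mathcal E_x$ is finite dimensional.

\emph{Step 3: the scaling limit.} By \eqref{eq:diverge}, applied to a basis of $\Lambda$, we have $\|F\|_x\to\infty$ in probability. So $f=F/\|F\|_x$ is tight in $W^\Lambda$. From now on, let $T\to\infty$ along a sequence for which the law of $(x,f)$ converges to a measure $m$. By \eqref{eq:direction}, its fibre $m_x$ is carried by the unit sphere of $\mathcal E_x$. If $S$ acts trivially on $V$, then $\Lambda=\ZZ v_0$, and Step 2 gives $\bigcap_\gamma W_x^\gamma=0$. Then $\mathcal E_x=0$, which is absurd. So $V$ is a non-trivial irreducible $S$-module.

The formula $(\gamma f)(u)=\bar c(\gamma,x)f(\gamma^{-1}u)$ defines a linear cocycle $\mathcal E_x\to\mathcal E_{\gamma.x}$. By \eqref{eq:E},
\[
f_{\gamma.y,t}=\gamma f_{y,t}/\|\gamma f_{y,t}\|_{\gamma.x}+o(1),
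\]
so $m$ is $\Gamma$-invariant. By (P1), we can identify the spaces $\mathcal E_x$ with one space $\mathcal E$ in such a way that all $m_x$ have the same image $\nu$ on $\PP\mathcal E$, and the cocycle takes values in $\GL(\mathcal E)_\nu$. Let $Q$ be the compact space of rays lying over the support of $\nu$. The identity component of $I_\nu$ fixes $Q$ pointwise. Hence $\Gamma$ acts on $Q$ by a cocycle $k(\gamma,x)$ with values in the compact group $K_0=\GL(\mathcal E)_\nu/I_\nu^0$.

View $Q$ inside the unit sphere of $\mathcal E_x\subset W^\Lambda$, and let $q(y,t)\in Q$ be a measurably chosen point closest to $f_{y,t}$ in a product metric. Then
\[
f_{y,t}=q(y,t)+o(1)\quad\text{and}\quad q(\gamma.y,t)=k(\gamma,x)q(y,t)+o(1).
\]

\emph{Step 4: the spectral gap.} Let $\Gamma\ltimes V$ act on $Y_\infty\times[1,T]\times K_0$ by
\[
\gamma.(y,t,k)=(\gamma.y,t,k(\gamma,x)k),\qquad v.(y,t,k)=(v.y,t,k).
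\]
For $\phi\in C(Q)$, the function $\Psi(y,t,k)=\phi(k^{-1}q(y,t))$ is asymptotically $\Gamma$-invariant in $L^2$. So is its component $\Psi'$ orthogonal to the $V$-invariant functions. We now argue as in the classical proof of relative property (T). The spectral measure of $\Psi'$ lives on $V^*\setminus\{0\}$ and is asymptotically $\Gamma$-invariant in total variation. Unless $\|\Psi'\|_2\to0$, its images accumulate at a non-zero, finite, $\Gamma$-invariant measure on $\PP V^*$. Averaging over $S/\Gamma$ and applying (P2) shows that there is no such measure.

Hence $\sup_{v\in V}\|\Psi\circ v-\Psi\|_2\to0$. The continuous pseudometrics $\big(\int_{K_0}|\phi(k^{-1}q)-\phi(k^{-1}q')|^2dk\big)^{1/2}$ separate the points of the compact space $Q$. It follows that
\begin{equation}\label{eq:invariant}
f_{v.y,t}=f_{y,t}+o(1)\quad\text{uniformly in }v\in V.
\end{equation}

\emph{Step 5: the contradiction.} Fix $u\in\Lambda$ and $\chi\in W^*$. Let $s=\arctan\chi(f(u))$, extended by zero to $Y\times[1,T]$. By \eqref{eq:invariant}, the $L^2$-distance from $s$ to the $V$-invariant functions tends to zero. For $y=(x_1,x_2)$ we have $\chi(F(u))=h_t(x_1)-h_t(x_2)$, where $h_t=\chi(b(tu,\cdot))$ and $tu$ is lifted to $Z^+$ by a Borel section.

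Let $p_t(x_1)$ be the measure of the set $\{h_t\leq h_t(x_1)\}$ in the $V$-ergodic component of $x_1$. Integrating a $V$-invariant function on $Y$ over either variable gives the same function on $X_1\erg V$. Therefore $p_t(x_1)-p_t(x_2)$ is orthogonal to all $V$-invariant functions. Its sign is never opposite to that of $s$, so
\[
\int|s|\,|p_t(x_1)-p_t(x_2)|=\int s\,\big(p_t(x_1)-p_t(x_2)\big)\longrightarrow0.
\]
For every $t$ and $\delta>0$, the set where $h_t(x_1)\neq h_t(x_2)$ and $|p_t(x_1)-p_t(x_2)|\leq\delta$ has $\eta$-measure at most $2\delta$. We conclude that $s=o(1)$. Thus $f(u)=o(1)$ for every $u\in\Lambda$, which contradicts $\|f\|_x=1$.
\end{proof}

The next lemma brings us back from the square to the space itself.

\begin{lem}\label{lem:undouble}
In the situation of Proposition \ref{prop:key}, there is a measurable map $\phi\colon X_1\to W$ such that $b(v,x)-\phi(v.x)+\phi(x)$ is a $V$-invariant function of $x$ for every $v\in Z^+$.
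\end{lem}

\begin{proof}
Working in coordinates, we may assume that $W=\RR$. By Lemma \ref{lem:tight}, $\beta(v,y)=\psi(v.y)-\psi(y)$ for some $\psi\colon Y\to\RR$. We normalize $\psi$ to have median zero on each $V$-ergodic component. On the relative cube of $X_1$, the function
\[
d\psi(x_1,x_2,x_3)=\psi(x_2,x_3)-\psi(x_1,x_3)+\psi(x_1,x_2)
\]
is $V$-invariant. We show that it is bounded by a function on $X_1\erg V$.

Let $l_\varepsilon(y)$ be the least length of a closed interval which has mass at least $1-\varepsilon$ for the law of $\psi$ on the ergodic component of $y$. Ergodic components of the cube project onto ergodic components of $Y$, and $d\psi$ is constant on them. Hence
\[
l_{1/4}(x_1,x_3)\leq l_{1/8}(x_1,x_2)+l_{1/8}(x_2,x_3).
\]
The laws of $l_{1/8}(x_1,\cdot)$ and $l_{1/8}(\cdot,x_3)$ are $V$-invariant functions of $x_1$ and $x_3$. Choosing $x_2$ for which both terms are below their upper quartiles, we get $l_{1/4}\leq C$ for a function $C$ on $X_1\erg V$. So $|\psi|\leq C$ on at least three quarters of each ergodic component, and therefore $|d\psi|\leq3C$.

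We can now define the $V$-invariant function $\psi_0(x_1,x_2)=\int d\psi(x_1,x_2,x_3)\,dx_3$, the integral being taken over the fibre. It satisfies $d\psi_0=d\psi$. Thus $(\psi-\psi_0)(x_1,x_2)=\phi(x_1)-\phi(x_2)$, where $\phi(x)$ is the least median of $(\psi-\psi_0)(x,\cdot)$. It follows that $b(v,x)-\phi(v.x)+\phi(x)$ takes the same value at $x_1$ and $x_2$ for almost all $(x_1,x_2)\in Y$, as required.
\end{proof}

\begin{thm}\label{thm:linear}
After changing $c$ within its cohomology class, while keeping \eqref{eq:normal}, there is an $N$-invariant measurable family of isomorphisms $\theta_x\colon N\to N'$ such that, for $n\in N$ and $g\in G$,
\[
c(n,x)=\theta_x(n)\quad\text{and}\quad\theta_{g.x}(gng^{-1})=c(g,x)\theta_x(n)c(g,x)^{-1}.
\]
\end{thm}

\begin{proof}
We first make every $c(g,\cdot)$ invariant under $N$, using transfer functions with values in $N'$. This invariance holds modulo $N'$, and we proceed down a composition series of the $H$-module $\mf n'$. Working modulo a term of this series, we may assume that $W$ is a normal subgroup and that $c(g,\cdot)$ is $N$-invariant modulo $W$. Write $c=b\,\hat c$, where $b$ takes values in $W$ and $\hat c(g,\cdot)$ is $N$-invariant. If $\equiv$ denotes equality modulo $N$-invariant functions of $x$, then
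\begin{align}
b(gg',x)&\equiv b(g,g'.x)+\rho(g,g'.x)b(g',x),\label{eq:b1}\\
b(g,n.x)-b(g,x)&\equiv b(gng^{-1},g.x)-\rho(g,x)b(n,x),\qquad n\in N.\label{eq:b2}
\end{align}
We use the following consequence of Poincar\'e recurrence: if $\psi(n.x)-\psi(x)$ is invariant under $n$, then it is zero.

We show, by induction up a composition series of $N$, that $b(z,\cdot)$ can be made $N$-invariant for all $z$ in a given term. Suppose this holds for $Z$, and let $Z^+$ be the next term. By \eqref{eq:b2} and recurrence, every $b(g,\cdot)$ is $Z$-invariant. By \eqref{eq:b1}, Proposition \ref{prop:key} applies to $b$. After changing $c$ by the map $\phi$ of Lemma \ref{lem:undouble}, the function $b(v,\cdot)$ is $Z^+$-invariant for $v\in Z^+$. By \eqref{eq:b2} and recurrence, so is every $b(g,\cdot)$. Now let $n\in N$ and $v\in Z^+$. They commute modulo $Z$, so \eqref{eq:b1} gives
\[
b(v,n.x)-b(v,x)\equiv b(n,v.x)-b(n,x)=0.
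\]
By recurrence, $b(v,\cdot)$ is $N$-invariant. This completes the induction. At $Z=N$, \eqref{eq:b2} shows that every $b(g,\cdot)$ is $N$-invariant, as desired.

The cocycle identity now says that $c(\cdot,x)$ agrees on $N$ with a measurable, hence continuous, homomorphism $\theta_x$, and it gives the stated equivariance. The kernels of the $\theta_x$ are connected and form a $G$-equivariant family of subgroups of $N$. By (P2) and ergodicity, they are equal to a single subgroup $M$. Then $M\prec1\prec1$, so $M$ is compact by Lemma \ref{lem:prec}, and hence trivial. Thus $\theta_x$ is injective. By symmetry $\dim N=\dim N'$, so $\theta_x$ is an isomorphism.
\end{proof}

\section{Measure equivalence of connected groups}

We can now prove the classification. Together with Proposition \ref{prop:standard}, the following result is Theorem A.

\begin{thm}\label{thm:main}
Two standard groups $G$ and $H$ are ME if and only if there is an isomorphism $P_G\to P_H$ carrying $O_G$ onto $O_H$, and $\pi_G$ and $\pi_H$ are both injective or both non-injective.
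\end{thm}

\begin{proof}
We first show that the conditions are sufficient. Identify $P_G=P_H=P$ and $O_G=O_H=O$, and put $A=G/P$ and $A'=H/P$. If $\pi_G$ and $\pi_H$ are injective, they identify $A$ with $A'$. Either this group is trivial and $G=H$, or it is non-compact and Lemma \ref{lem:glue} applies with the same action on both sides.

If they are not injective, their kernels are closed and non-compact by Lemma \ref{lem:structure}. Choose free, mixing, pmp actions $A\curvearrowright Z$ and $A'\curvearrowright Z'$, with cross section cocycles $a$ and $a'$. The action $A\curvearrowright Z\times O$ is induced from the properly ergodic action $\ker\pi_G\curvearrowright Z$. So $\pi_G\circ a$ is recurrent and has trivial Mackey action, and the same holds for $\pi_H\circ a'$.

The number $\Delta_A(gP)$ is determined by $\Delta_G(g)$ and $\det\Ad(g)|_{\mf p}$. Hence there is one homomorphism $\delta\colon O\to\RR_+$ with $\Delta_A=\delta\circ\pi_G$ and $\Delta_{A'}=\delta\circ\pi_H$. The cocycles $(\pi_G\circ a,\Delta_A\circ a)$ and $(\pi_H\circ a',\Delta_{A'}\circ a')$ are therefore recurrent, and both have the Mackey action $(O\times\RR_+)/\operatorname{graph}(\delta)$. Non-null subsets of the cross sections are again cross sections. Theorem \ref{thm:GS} thus provides the hypothesis of Lemma \ref{lem:glue}, and $G$ and $H$ are ME.

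Conversely, let $G$ and $H$ be ME, and let $c$ and $\theta_x$ be as in Theorem \ref{thm:linear}.

\emph{Step 1: a common linear image.} Let $\mf s_h$ be the sum of the higher rank factors of $\mf s$, viewed as a quotient of $\mf g$. Let $\kappa$ be the representation $\Ad\oplus\Ad\oplus\Delta_G$ of $G$ on $\mf m=\mf s_h\oplus\mf n\oplus\RR$, and define $\kappa'$ and $\mf m'$ in the same way for $H$. We claim that there are isomorphisms $\Theta_x\colon\mf m\to\mf m'$, respecting the three summands, with
\begin{equation}\label{eq:Theta}
\kappa'(c(g,x))=\Theta_{g.x}\,\kappa(g)\,\Theta_x^{-1}.
\end{equation}
On $\mf n$ we take the derivative of $\theta_x$. On $\mf s_h$ we apply Theorem \ref{thm:simple} to the couplings of $L_i$ and $L_i'$ given by Lemma \ref{lem:prec}. For the last summand, form the two product measures on $\Omega\simeq G\times X'\simeq H\times X$ using right Haar measures. The first is $H$-invariant and is scaled by $\Delta_G^{-1}$ under $G$, and symmetrically for the second. Their Radon--Nikodym derivative is therefore multiplied by $\Delta_H(h)/\Delta_G(g)$ under $(g,h)$, which gives the required scalar. This proves the claim. By \eqref{eq:Theta}, $\Theta_x$ is $N$-invariant.

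The groups $J=\kappa(G)$ and $J'=\kappa'(H)$ are closed, since they are connected linear groups with triangularizable radical. By \eqref{eq:Theta}, the Lie algebra of $\Theta_x^{-1}J'\Theta_x$ depends $G$-equivariantly on $x$. By (P2) and ergodicity, it is constant and normalized by $J$. Identify $\mf m'$ with $\mf m$ by a generic $\Theta_{x_0}$. Then $J$ and almost all $\Theta_x$ lie in the normalizer $\mathcal N$ of $J'$. The law of $\Theta_x$ in $\mathcal N/J'$ is right invariant under $J$, so $J$ has relatively compact image in $\mathcal N/J'$. In particular $\kappa(\iota\tilde S)\subset J'$, and $JJ'/J'$ is solvable.

The Lie algebra of $JJ'$ is spanned by operators with real eigenvalues. So it has real traces on every composition factor of $\mf m\otimes\CC$. Its radical acts on these factors by scalars, and hence has real eigenvalues. Thus $JJ'$ is closed, and $JJ'/J'$ is the quotient of a connected triangularizable group by the connected subgroup $\kappa'(R')$. Being compact, it is trivial. So $J\subset J'$. By symmetry $\dim J'\leq\dim J$, and therefore $J=J'$.

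The class of $\Theta_x$ modulo $J$ is now $G$-invariant, so $\Theta_x\in J$ by the choice of $x_0$. Write $\Theta_x=\kappa'(h_x)$ with $h_x$ a Borel function of $\Theta_x$, and put $c_1(g,x)=h_{g.x}^{-1}c(g,x)h_x$. With $N$ and $N'$ identified by $\theta_{x_0}$, we obtain
\begin{equation}\label{eq:final}
\kappa'(c_1(g,x))=\kappa(g)\quad\text{for }g\in G,\qquad c_1(n,x)=n\quad\text{for }n\in N.
\end{equation}

\emph{Step 2: the Lie algebras and the outer action.} Levi subalgebras are conjugate. After replacing $\mf s'$ by a conjugate in $H$, we therefore have $\kappa(\mf s)=\kappa'(\mf s')$. Since $\mf s\simeq\mf s'$, the kernels of $\kappa|_{\mf s}$ and $\kappa'|_{\mf s'}$ are isomorphic. So we can identify $\mf s$ with $\mf s'$ in such a way that $\kappa=\kappa'$ on it. This identifies $\mf p=\mf s\ltimes\mf n$ with $\mf p'$.

Both $\kappa(\mf r^{\mf s})$ and $\kappa'((\mf r')^{\mf s})$ are the centralizer of $\kappa(\mf s)$ in the radical of the Lie algebra of $J$. The group $O_G$ is the image of $\exp\mf r^{\mf s}$, which acts trivially on $\mf s$ and through $\kappa$ on $\mf n\oplus\RR$, and likewise for $O_H$. Once we know that $\zeta=\zeta'$, it follows that $P_G=G(\mf p,\zeta)=P_H$ and $O_G=O_H$.

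\emph{Step 3: the central data.} Both $\zeta$ and $\zeta'$ vanish on the rank one factors. Let $\tilde S_h\leq\tilde S$ be the product of the higher rank factors, which has property (T) \cite{BHV}. By \eqref{eq:final}, the map
\[
e(s,x)=\iota'(s)^{-1}c_1(\iota(s),x),\qquad s\in\tilde S_h,
\]
takes values in $\ker\kappa'$. Put $\mf w=[\mf s,\mf z(\mf n)]$, which is an ideal in the Lie algebra of $H$. For $k\in\ker\kappa'$, the restriction of $\Ad(k)-1$ to $\mf s_h\subset\mf s$ takes values in $\mf n\cap\ker\kappa'=\mf z(\mf n)$. It is a Lie algebra cocycle and $\mf s_h$ is perfect, so it takes values in $\mf w$. Thus $\iota'(\tilde S_h)$ centralizes $\ker\kappa'/\exp\mf w$, and $e$ is a cocycle into this group.

This group is an extension of a product of some of the rank one groups $L_i'$ by an amenable group. The image of $e$ in each of these $L_i'$ is a coboundary, because $\iota(\tilde S_h)\subset M_i\prec M_i'$. So $e$ is cohomologous to a cocycle into an amenable group, and it is tight modulo $\exp\mf w$ by Lemma \ref{lem:tight}.

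For $\gamma\in\pi_1(S)\cap\tilde S_h$, \eqref{eq:final} gives $e(\gamma,x)=\exp(\zeta(\gamma)-\zeta'(\gamma))$. The image of the homomorphism $\zeta-\zeta'$ is therefore bounded modulo $\mf w$, and hence contained in $\mf w$. It is also centralized by $\mf s$, so it is zero.

\emph{Step 4: injectivity.} Suppose that $\pi_H$ is injective, so that $D'\subset N'$ by Lemma \ref{lem:structure}. Note that $D=R\cap\ker\kappa$ and $D'=R'\cap\ker\kappa'$. On $D$, the cocycle $c_1$ takes values in $\ker\kappa'$, and it is tight modulo $R'$ by \eqref{eq:normal}. The group $\ker\kappa'/D'$ embeds in $S'$ as a normal, hence closed, subgroup. So $c_1$ is tight on $D$ modulo $D'$, and therefore $c$ is tight on $D$ modulo $N'$. As $c(D\times X)\subset R'$, Lemma \ref{lem:tight} applied in $R'/N'$ gives $D\prec N'$.

Since $N'\prec N$, Lemma \ref{lem:prec} shows that $DN/N$ is relatively compact in $R/N$, and hence trivial. Thus $\pi_G$ is injective. The converse follows by symmetry.
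\end{proof}

\end{document}
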